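\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Sl}{\mathcal{S}_\ell}
\newcommand{\hX}{\widehat X}
\newcommand{\oskel}{^{(1)}}
\DeclareMathOperator{\Car}{Car}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Area}{Area}

\title[Cubulating random quotients of free products]{The Threshold for Cubulating Random Quotients of Free Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

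\begin{abstract}
We determine the density at which a random quotient of a free product of finitely generated groups ceases to be cubulated, in the model of Einstein, Krishna M S, Montee, Ng and Steenbock. The following hold with overwhelming probability. Below density $1/4$ the quotient is cubulated relative to the free factors, and it is cubulated exactly when the factors are; the earlier bound was $1/6$. At density $1/4$ and above it has Property (T), whatever the factors. Passing from one behavior to the other changes the number of relators only by a factor polynomial in their length.
\end{abstract}

\maketitle

\section{Introduction}

In Gromov's density model one kills $(2k-1)^{d\ell}$ random cyclically reduced words of length $\ell$ in a free group of rank $k$, and lets $\ell\to\infty$. For $d<1/2$ the result is infinite and hyperbolic \cite{Gro,Oll}. Ollivier and Wise \cite{OW} proved that for $d<1/6$ it is \emph{cubulated}, meaning that it acts properly and cocompactly on a CAT(0) cube complex. For $d<1/5$ they found an action with unbounded orbits. The second bound was raised to $5/24$ by Mackay and Przytycki \cite{MP}, to $3/14$ by Montee \cite{Mon}, and to $1/4$ in a preprint of Ashcroft \cite{Ash}. These three papers do not establish properness. In the other direction, Property (T) holds for $d>1/3$ \cite{Zuk,KK}. Oppenheim \cite{Opp} recently lowered this to $d>1/4$, leaving the critical density open.

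\subsection{Random quotients of a free product}

Einstein, Krishna M S, Montee, Ng and Steenbock \cite{EKMNS} introduced a counterpart of Gromov's model for free products. We recall it, allowing any number of relators.

\begin{defn}\label{def:model}
Fix $m\ge1$ and a tuple $\mc G=(G_1,\dots,G_n)$ of $n\ge2$ nontrivial groups with finite generating sets, other than $(\mathbb Z/2,\mathbb Z/2)$. Let $B_i$ consist of the nontrivial elements of $G_i$ of length at most $m$, and put $B=\bigsqcup_i B_i$. A word in the alphabet $B$ is \emph{reduced} if consecutive letters come from different factors. Let $\Sl$ be the set of reduced words of length $\ell$ whose first and last letters also come from different factors. If $n=2$ we take $\ell$ even, so that $\Sl\neq\varnothing$.

A \emph{random quotient with $N$ relators} is the quotient $G$ of $G_1*\dots*G_n$ by independent uniform elements $r_1,\dots,r_N$ of $\Sl$. When $N=\lfloor|\Sl|^d\rfloor$, with $0<d<1$, we write $G\sim\mc{FPD}(\mc G;d,m,\ell)$. An event holds \emph{with overwhelming probability} if its probability tends to $1$ as $\ell\to\infty$.
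\end{defn}

For $d<1/2$, with overwhelming probability the factors embed and $G$ is hyperbolic relative to them \cite[Theorem 1.2]{EKMNS}.

\subsection{Cube complexes and Property (T)}

Following \cite{EG20}, an action of $G$ on a CAT(0) cube complex is \emph{relatively geometric} if it is cocompact, every $G_i$ stabilizes a cube, and every infinite cube stabilizer is conjugate to a finite index subgroup of some $G_i$. If such an action exists, $G$ is \emph{cubulated relative to the factors}. By \cite[Theorem 1.5]{EKMNS} this is the case for $d<1/6$, and in that range $G$ is cubulated if the factors are. We find the exact range in which these conclusions hold.

\begin{theorem}\label{thm:density}
Let $G\sim\mc{FPD}(\mc G;d,m,\ell)$. The following hold with overwhelming probability.
\begin{enumerate}
\item If $d<1/4$, then $G$ is cubulated relative to the factors, and $G$ is cubulated if and only if every $G_i$ is.
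\item If $d\ge1/4$, then $G$ has Property (T). If $1/4\le d<1/2$, then $G$ is neither cubulated nor cubulated relative to the factors.
\end{enumerate}
\end{theorem}

This follows from a finer statement, which locates the transition up to a power of $\ell$. In terms of density, the window has width $O(\log\ell/\ell)$.

\begin{theorem}\label{thm:window}
Let $G$ be a random quotient with $N=N(\ell)\ge1$ relators, and let $c=10^5$. There is a constant $c'$, depending only on $\mc G$ and $m$, such that the following hold with overwhelming probability.
\begin{enumerate}
\item If $N\le\ell^{-c}|\Sl|^{1/4}$, then
\begin{enumerate}
\item $G$ acts relatively geometrically, with unbounded orbits, on a CAT(0) cube complex;
\item $G$ is cubulated if and only if every $G_i$ is;
\item $G$ acts metrically properly on a CAT(0) cube complex if and only if every $G_i$ does.
\end{enumerate}
\item If $N\ge c'\ell^{-1}|\Sl|^{1/4}$, then $G$ has Property (T).
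\end{enumerate}
\end{theorem}

In particular, Questions 1.8 and 1.9 of \cite{EKMNS} have positive answers. They ask for cocompact actions below $3/14$, unbounded actions below $1/4$, and Property (T) above $1/3$.

The walls of \cite{OW,EKMNS} join opposite edges of relator cells. In Gromov's model such walls cross themselves above density $1/5$. The idea of changing the matching where cells overlap heavily comes from \cite{MP,Mon} and from the bent walls of Odrzyg\'o\'zd\'z \cite{Odr}. Our main new tool is a partial order on the cells which prescribes all of these changes. When the turn of a cell comes, we set aside the pairs of its edges that smaller cells have already joined, and match the remaining edges antipodally. Hyperplanes of the factors are incorporated by the blow-up and subdivision of Martin and Steenbock \cite{MS}, as in \cite{EKMNS}.

For Property (T) we combine harmonicity with subwords of length at most about $\ell/4$, as Oppenheim does \cite{Opp}. A martingale estimate and Grothendieck's inequality take the place of his spectral estimates, and allow us to reach the critical density.

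\begin{remark}
By \cite[Corollary 1.7]{EG22}, a group that is cubulated relative to residually finite subgroups is residually finite. So below density $1/4$ residual finiteness passes from the factors to $G$. We do not treat the variant \cite[Theorem 7.5]{EKMNS}, in which the factors carry peripheral structures of their own.
\end{remark}

We have not optimized $c$, and we do not determine the exact power of $\ell$.

\begin{question}
Does Theorem \ref{thm:window}(1) hold for every $c>1$?
\end{question}

\subsection{Outline}
Section \ref{sec:space} recalls the model space $X$. In Section \ref{sec:iso} we bound the overlaps within any set of polynomially many cells. Section \ref{sec:walls} constructs the walls and shows that they cut geodesics. In Section \ref{sec:cubulate} we study the dual cube complex and prove Theorem \ref{thm:window}(1). Section \ref{sec:T} proves Theorem \ref{thm:window}(2) and deduces Theorem \ref{thm:density}.

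\section{Random words and the model space}\label{sec:space}

Throughout, $\ell$ is large and $L=2\ell$. Constants in $O(\cdot)$, and the constants $c_1,c_2,\dots$, depend only on $\mc G$ and $m$.

\subsection{Random words}
Let $\mathsf A$ be the $B\times B$ matrix with $\mathsf A(s,s')=1$ if $ss'$ is reduced and $0$ otherwise. It is symmetric and irreducible, with Perron eigenvalue $\lambda>1$ and positive unit eigenvector $u$. For $n\ge3$ it is primitive. For $n=2$ its only other nonzero eigenvalue is $-\lambda$, with eigenvector obtained from $u$ by changing sign on $B_2$. Thus there are $O(\lambda^k)$ reduced words of length $k$, and $|\Sl|=\tr\mathsf A^\ell\asymp\lambda^\ell$.

Consider the Markov chain with transitions $\mathsf P(s,s')=\mathsf A(s,s')u(s')/(\lambda u(s))$, started from its stationary distribution $u^2$. It gives a reduced word $w=s_1\cdots s_k$ probability $\mu(w)=u(s_1)u(s_k)\lambda^{1-k}$. By the spectral decomposition of $\mathsf A$ there is $\rho<1$ such that, for $k\le\ell$, any $k$ given cyclically consecutive letters of a relator spell $w$ with probability
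\begin{equation}\label{eq:markov}
\frac{\mathsf A^{\ell-k+1}(s_k,s_1)}{\tr\mathsf A^\ell}=\mu(w)\bigl(1+O(\rho^{\ell-k})\bigr).
\end{equation}
In particular, with overwhelming probability every letter of $B$ occurs in $r_1$.

\subsection{The complex \texorpdfstring{$X$}{X}}
The graph $X\oskel$ has \emph{central vertices} $g\in G$, \emph{factor vertices} $gG_i$, and an edge from $g$ to $gG_i$ for each $g$ and $i$. For each $g\in G$ and each relator $s_1\cdots s_\ell$ attach an $L$-gon, based at $g$, which passes through $g,gs_1,gs_1s_2,\dots$ and the factor vertices between them. We call these polygons \emph{cells}. The group $G$ acts freely on the central vertices, the edges and the cells of the resulting complex $X$. Below density $1/2$, with overwhelming probability the cyclic permutations of the relators and their inverses are all distinct, and $X$ is the complex $X_{\mc R}$ of \cite{EKMNS}.

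We write $d_X$ for the path metric on $X\oskel$. A \emph{circuit} is an embedded cycle. A graph is \emph{fine} if each edge lies in finitely many circuits of each length \cite{Bow}. A disk diagram is \emph{reduced} if no two faces are mirror images across a common edge. Every circuit of $X$ bounds a reduced disk diagram \cite[Section 3]{EKMNS}.

\begin{theorem}[{\cite[Section 5]{EKMNS}}]\label{thm:input}
Let $d<1/2$ and $0<\varepsilon<1-2d$. At density $d$, with overwhelming probability every reduced disk diagram $D$ over the relators satisfies
\[
|\partial D|\ge(1-2d-\varepsilon)L\Area(D).
\]
For large $\ell$ this inequality implies that the factors embed, that $X$ is contractible, that $X\oskel$ is fine and hyperbolic, and that $G$ is hyperbolic relative to the factors.
\end{theorem}

The inequality survives the deletion of relators. So whenever $N\le|\Sl|^{1/4}$ we may assume that $|\partial D|\ge\frac13L\Area(D)$, along with the consequences listed. All chains below have coefficients in $\mathbb F_2$, and $|\cdot|$ denotes the size of the support. For a subgraph it denotes the number of edges.

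\begin{lemma}\label{lem:basic}
If $N\le|\Sl|^{1/4}$, the following hold with overwhelming probability.
\begin{enumerate}
\item The boundary of each cell is a circuit.
\item Each $1$-cycle $z$ bounds a unique $2$-chain, which has at most $3|z|/L$ cells.
\item Each finite subgraph $\Gamma$ has first Betti number $b_1(\Gamma)\le6|\Gamma|/L$.
\item The graph $X\oskel$ is $\delta$-hyperbolic with $\delta=O(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As the factors embed, attaching paths do not backtrack. One that is not embedded contains a circuit of length at most $L/2$. A reduced diagram for this circuit has a single face. An interior edge would force a backtrack, so the circuit has length $L$, a contradiction.

(2) Write $z$ as an edge-disjoint union of circuits and fill each. Uniqueness holds because $X$ is a contractible $2$-complex.

(3) The fillings of the cycles in $\Gamma$ form a vector space of dimension $b_1(\Gamma)$. Together they involve at least $b_1(\Gamma)$ cells, and each of these cells occurs in half of the fillings. So some filling has at least $b_1(\Gamma)/2$ cells, and (2) applies.

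(4) After scaling the metric by $1/L$, we have a linear isoperimetric inequality whose mesh and constant are independent of $\ell$. Hence so is the hyperbolicity constant \cite[III.H.2.9]{BH}.
\end{proof}

\begin{lemma}\label{lem:infinite}
If $1\le N\le|\Sl|^d$ with $d<1/2$, then with overwhelming probability $G$ is infinite and fixes no vertex of $X$.
\end{lemma}

\begin{proof}
The graph $X\oskel$ contains a circuit, and its girth tends to infinity by Theorem \ref{thm:input}. If $G$ were finite, then $1=\chi(X)=|G|\bigl(1-n+N+\sum_i|G_i|^{-1}\bigr)$. So $|G|$ would divide $\prod_i|G_i|$, which would bound the girth. If $G$ fixed a vertex, one factor would contain another, giving a circuit of length $4$.
\end{proof}

\section{An isoperimetric inequality for large sets of cells}\label{sec:iso}

For a finite set $Y$ of cells, let $\deg(e)$ be the number of cells of $Y$ containing the edge $e$, and put
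\[
\sigma(Y)=\sum_{e:\ \deg(e)\ge2}\deg(e).
\]
The aim of this section is to show that on average a cell of $Y$ shares fewer than half of its edges. Set $K=L^{15}$.

\begin{theorem}\label{thm:overlap}
If $N\le\ell^{-c}|\Sl|^{1/4}$, then with overwhelming probability every set $Y$ of at most $K$ cells satisfies $\sigma(Y)\le(\ell-3)|Y|$.
\end{theorem}

The non-planar inequality of \cite[Section 4]{EKMNS} concerns diagrams of bounded complexity. Planar diagrams whose size grows with $\ell$ were counted in \cite{DJ}. Here $Y$ is neither bounded nor planar, and the task is to record enough of its overlaps using only $O(|Y|)$ arcs.

\subsection{Repeated subwords}
Let $w$ be a concatenation of relators, with $j$th letter $w_j$. A \emph{repeat} is a nonempty interval $J$ of positions within one relator, together with a map $\phi(j)=a\pm j$ from $J$ to the positions of $w$, such that $\phi(j)<j$ and $w_j=w_{\phi(j)}^{\pm1}$ for all $j\in J$. The two signs are the same. The \emph{gain} of the repeat is $|J|-\Lambda$, where $\Lambda=4\log_\lambda(K\ell)$.

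\begin{lemma}\label{lem:repeats}
With overwhelming probability, for all $q\le K$ and all distinct $i_1,\dots,i_q$, every family of repeats in $r_{i_1}\cdots r_{i_q}$ with disjoint intervals has total gain at most $q(\log_\lambda N+\Lambda)$.
\end{lemma}

\begin{proof}
Fix the indices and $h$ pairs $(J,\phi)$ with disjoint intervals of total length $T$. There are at most $N^q(2(K\ell)^3)^h$ such choices. If the pairs are repeats, the word is determined by its letters outside the intervals, and these form at most $q+h$ reduced words. So this happens with probability at most $c_1^{2q+h}\lambda^{-T}$. If the gain exceeds the stated bound, then $\lambda^{-T}\le N^{-q}(K\ell)^{-4(q+h)}$. The probability of failure is therefore at most
\[
\sum_{q\ge1}\sum_{h\ge0}\Bigl(\frac{c_1^2}{(K\ell)^4}\Bigr)^q\Bigl(\frac{2c_1}{K\ell}\Bigr)^h=o(1).\qedhere
\]
\end{proof}

\subsection{Bundling paths}
Given a family of paths in a forest, a \emph{bundle} is a set of two or three of the paths together with a common subpath, called its \emph{core}.

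\begin{lemma}\label{lem:bundles}
For any family of $t$ embedded paths in a finite forest there are at most $10t$ bundles with the following property. If an edge $e$ lies on at least two of the paths, then the bundles whose cores contain $e$ partition the paths through $e$.
\end{lemma}

\begin{proof}
Root each tree and cut each path at its point nearest the root. This gives at most $2t$ nontrivial paths, which we direct towards the root. Working from the leaves to the root, we partition the paths through each edge into blocks of size at most three.

At a vertex, take the blocks on the incoming edges. Delete from their blocks the paths that end here, and add the paths that start here as singletons. While there is a singleton and some other block, merge the two, splitting the result into two pairs if it has size four. Use the resulting partition on the outgoing edge. It contains a singleton only if that edge lies on just one path.

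Singletons arise only when a path starts or ends, so there are at most $4t$ merges. Each merge creates at most two blocks, and each deletion at most one. So at most $10t$ blocks of size two or three are created. Each persists along a path, which we take as its core.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:overlap}]
Assume the conclusions of Lemmas \ref{lem:basic} and \ref{lem:repeats}, and let $k=|Y|$. For $t\ge1$ let $\Gamma_t$ be the graph formed by the edges with $\deg(e)\ge t$. These graphs are nested, so $\Gamma_1$ has a spanning forest $F$ that contains a spanning forest of each $\Gamma_t$. Then
\[
\sum_{e\notin F}\deg(e)=\sum_t b_1(\Gamma_t)\le\frac6L\sum_t|\Gamma_t|=6k.
\]
Cut the boundary of each cell of $Y$ at its base vertex and remove the edges outside $F$. This leaves at most $7k$ paths in $F$, and Lemma \ref{lem:bundles} gives at most $70k$ bundles.

As in \cite{Oll}, renumber the relators used by $Y$ as $r_1,\dots,r_q$ so that their multiplicities in $Y$ satisfy $m_1\ge\dots\ge m_q$. In a cell with relator $r_i$, label the $j$th edge by $(i,j)$, and order labels lexicographically. Since $G$ acts freely on edges, distinct cells give distinct labels to a common edge. Along a core, the order of the labels of two paths changes at most once. So after cutting each core into at most four pieces, we have at most $280k$ bundles, on each of which the order is constant.

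Consider such a bundle, with $a$ paths and a core of length $t$. The core has at least $t/2-1$ interior factor vertices. At each of them the cells of the bundle read equal or inverse letters, according to their orientations, because the factors embed. So each path other than the least one gives a repeat in $r_1\cdots r_q$, with $\phi$ pointing to the least path. Assign this repeat to the cell containing the path, omitting it if it is empty. The repeats assigned to one cell have disjoint intervals. As $a/2\le a-1\le2$, the total gain over all cells is at least
\[
\tfrac14(\sigma(Y)-6k)-560k(\Lambda+1).
\]

Let $\kappa_i$ be the largest total gain of a cell with relator $r_i$. The repeats of such a cell point into $r_1\cdots r_i$. So Lemma \ref{lem:repeats} gives $\kappa_1+\dots+\kappa_j\le j(\log_\lambda N+\Lambda)$ for each $j$. With $m_{q+1}=0$, the total gain is therefore at most
\[
\sum_i m_i\kappa_i=\sum_j(m_j-m_{j+1})(\kappa_1+\dots+\kappa_j)\le k(\log_\lambda N+\Lambda).
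\]
Since $\Lambda=64\log_\lambda\ell+O(1)$, we conclude that
\[
\sigma(Y)/k\le4\log_\lambda N+2244\Lambda+O(1)\le\ell-(4c-143616)\log_\lambda\ell+O(1)\le\ell-3.\qedhere
\]
\end{proof}

\section{Building walls below density \texorpdfstring{$\frac14$}{1/4}}\label{sec:walls}

This section and the next involve no probability. We assume that the conclusions of Section \ref{sec:space} and Theorem \ref{thm:overlap} hold, and that every letter occurs in a relator.

\subsection{Hulls and an order on the cells}
Let $A$ be a subgraph of $X\oskel$ with $|A|\le K$, and let $Y$ be a set of at most $K$ cells. An edge of $C\in Y$ is \emph{covered} if it lies in $A$ or in another cell of $Y$. Writing $s(C)$ for the number of covered edges of $C$, we have
\begin{equation}\label{eq:covered}
\sum_{C\in Y}s(C)\le\sigma(Y)+|A|\le(\ell-3)|Y|+|A|.
\end{equation}
We say that $Y$ is \emph{supported by $A$} if $s(C)\ge\ell$ for all $C\in Y$. In this case $|Y|\le|A|/3$. The union of two supported sets thus has at most $K$ cells, and is again supported.

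\begin{defn}
The \emph{hull} $H(A)$ is the largest set of at most $K$ cells supported by $A$. For a cell $C$ put $H(C)=H(\partial C)$. We write $C'\prec C$ if $C'\in H(C)$ and $C'\ne C$.
\end{defn}

Note that $C\in H(C)$, and that
\begin{equation}\label{eq:hull}
|H(A)|\le|A|/3.
\end{equation}

\begin{lemma}\label{lem:order}
\leavevmode
\begin{enumerate}
\item If $C'\prec C$, then $H(C')\subsetneq H(C)$.
\item Suppose that $|Y|\le K/L$, and that each $C\in Y$ has at least $\ell$ edges that lie in $A$, in another cell of $Y$, or in a cell $C'\prec C$. Then $Y\subseteq H(A)$.
\item A geodesic edge path meets the boundary of a cell in a path of length at most $\ell$, if at all.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set $H(C)\cup H(C')$ is supported by $\partial C$, which gives the inclusion. Suppose the two hulls are equal. Each of their cells differs from $C$ or from $C'$, and so shares at least $\ell$ edges with the other cells. Then $H(C)$ is supported by the empty graph, contrary to \eqref{eq:hull}.

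(2) The set $\bigcup_{C\in Y}H(C)$ has at most $K$ cells and is supported by $A$.

(3) Let $\gamma$ be a geodesic between distinct vertices of $\partial C$, and let $\alpha$ be an arc of $\partial C$ with the same endpoints. Fill $\gamma+\alpha$, and replace $\alpha$ by the complementary arc if $C$ occurs in the filling. We get $\gamma=\alpha+\partial D_1+\dots+\partial D_j$, with $j\le6$ distinct cells $D_i\ne C$. Apply \eqref{eq:covered} to $\{C,D_1,\dots,D_j\}$ and $A=\gamma$:
\[
|\alpha|+2\ell j\le(\ell-3)(j+1)+|\gamma|.
\]
As $|\gamma|\le|\alpha|$, this forces $j=0$, so $\gamma\subseteq\partial C$.
\end{proof}

\subsection{Blowing up and subdividing}
Let each $G_i$ act on a CAT(0) cube complex $Q_i$, possibly a point, with base vertex $o_i$. Subdivide $Q_i$ cubically, and replace it by the combinatorial convex hull of $G_io_i$. Now every hyperplane separates two points of this orbit. For $s\in B_i$ fix a combinatorial geodesic $\alpha_s$ from $o_i$ to $so_i$; its length is even. Fix an integer $M\ge1$ with $M\ge\ell\max_s|\alpha_s|$.

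Form a $G$-complex $\hX$ from $X$ as follows. Replace each factor vertex $v=gG_i$ by a copy $Q_v=gQ_i$ of $Q_i$. Replace the edge from $g$ to $gG_i$ by a path of $M$ edges from $g$ to $go_i$. Attach a polygon $\widehat C$ for each cell $C$, crossing the complexes $Q_v$ along the appropriate translates of the $\alpha_s$. There is an equivariant map $p\colon\hX\to X$ collapsing each $Q_v$ to $v$. Since the $Q_v$ are contractible, $\hX$ is simply connected.

A \emph{polygonal node} is an edge of one of the paths of length $M$, and a \emph{cubical node} is a hyperplane of some $Q_v$. We identify a hyperplane with its set of dual edges, so that the nodes partition the edges of $\hX$. For a node $x$, let $p(x)\in X\oskel$ be the image of the midpoint of any of its edges. We say that $x$ lies \emph{over} any set containing $p(x)$.

Since $\partial C$ is embedded and the $\alpha_s$ are geodesics, the edges of $\partial\widehat C$ belong to distinct nodes. These are the \emph{nodes of $C$}, and they are cyclically ordered. Among them $ML$ are polygonal, and an even number $\varphi_C\le M$ are cubical.

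Every node is a node of some cell. Indeed, every letter occurs in a relator, and the $G_i$-translates of the paths $\alpha_s$, $s\in B_i$, form a connected graph containing $G_io_i$, which therefore crosses every hyperplane.

\subsection{Chords and hypergraphs}
We now join certain pairs of nodes of each cell $C$ by \emph{chords}, using induction on $|H(C)|$. By Lemma \ref{lem:order}(1), the chords of all cells $C'\prec C$ are already defined.

Call two nodes of $C$ \emph{linked} if they are joined by a path of chords of cells $C'\prec C$. This is an equivalence relation. From each class \emph{discard} pairs of nodes until at most one node is left, and call the remaining nodes \emph{active} in $C$. If $b_C$ nodes are discarded, the number of active nodes is
\begin{equation}\label{eq:active}
2a_C=ML+\varphi_C-b_C.
\end{equation}
Join by a chord each two nodes that are opposite in the cyclic order of the active nodes. We make these choices for one cell in each orbit and translate them, which is possible because $G$ acts freely on cells.

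\begin{defn}
A \emph{hypergraph} is a component of the graph whose vertices are the nodes and whose edges are the chords. A \emph{segment} of length $k$ is a path $x_0,\dots,x_k$ without backtracking in a hypergraph. Its \emph{cells} are the cells $C_1,\dots,C_k$ to which its successive chords belong.
\end{defn}

A hypergraph contains an even number of nodes of each cell, since the two nodes of a discarded pair lie in the same hypergraph, as do the ends of a chord. Its nodes also contain an even number of edges of each square. These edges thus form a cocycle on $\hX$, hence a coboundary. So each hypergraph determines a \emph{wall}: a partition of the vertices of $\hX$ into two halfspaces, such that an edge changes halfspace exactly when its node is in the hypergraph. We use the same letter for a hypergraph and its wall.

A chord of $C$ has two \emph{sides}, namely the two intervals of nodes of $C$ between its ends, ends included. A side may be much shorter than half of $\partial\widehat C$. The next lemma says that the smaller cells make up the difference.

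\begin{lemma}\label{lem:sides}
Choose one side for each of $t\ge1$ distinct chords of $C$. Let $E$ be the set of edges of $\partial C$ that lie in a cell $C'\prec C$ or lie under a polygonal node of a chosen side. Then
\[
M|E|\ge M\ell+t+\tfrac12(b_C-M).
\]
In particular $|E|\ge\ell$.
\end{lemma}

\begin{proof}
Each side contains $a_C+1$ consecutive active nodes, and we claim that their union contains at least $a_C+t$. If it contains all of them, this holds because $t\le a_C$. Otherwise cut the cycle at a missing active node, to obtain $t$ distinct intervals of size $a_C+1$ on a line.

A discarded node is an end of a chord of some $C'\prec C$. If it is polygonal, it therefore lies over an edge in $E$. Hence $M|E|\ge a_C+t+b_C-\varphi_C$. Now use \eqref{eq:active} and $\varphi_C\le M$. Finally, $|E|$ is an integer greater than $\ell-\frac12$.
\end{proof}

\subsection{Geometry of hypergraphs}
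In this subsection we prove that hypergraphs are quasi-isometrically embedded trees.

\begin{proposition}\label{prop:qi}
Every segment $x_0,\dots,x_k$ satisfies $d_X(p(x_0),p(x_k))\ge k/2$, and every point of a geodesic from $p(x_0)$ to $p(x_k)$ is within $L^6$ of some $p(x_j)$. In particular each hypergraph is a tree, and $p$ is injective on its nodes.
\end{proposition}

The main step is that short segments cannot leave a hull and come back.

\begin{lemma}\label{lem:convex}
Let $x_0,\dots,x_k$ be a segment with $k\le L^{13}$. Then its cells are distinct. Suppose that $A$ is a connected subgraph containing $p(x_0)$ and $p(x_k)$, with $|A|\le L^{14}$. Then every $C_j$ belongs to $H(A)$. Moreover, the $j$th chord has a side whose polygonal nodes all lie over edges of $A$ or of cells of $H(A)\setminus\{C_j\}$.
\end{lemma}

\begin{proof}
We first prove the assertions about $A$ for segments whose cells are distinct. Subdivide $X\oskel$ at the points $p(x)$. A side of the $j$th chord projects to a $1$-chain $\beta_j$ in $\partial C_j$ with boundary $p(x_{j-1})+p(x_j)$. The other side projects to $\beta_j+\partial C_j$. Choose a $1$-chain $\gamma$ in $A$ with boundary $p(x_0)+p(x_k)$. Then $\gamma+\sum_j\beta_j$ is a cycle, consisting of at most $|A|+kL$ whole edges of $X$. Let $\Delta$ be its filling, and let $Y$ consist of the cells of $\Delta$ and the $C_j$. By Lemma \ref{lem:basic}(2), $|Y|\le7L^{13}\le K/L$.

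Switch to the other side of the $j$th chord whenever $C_j$ occurs in $\Delta$. Then
\[
\gamma=\sum_j\beta_j+\sum_{D\in Y\setminus\{C_1,\dots,C_k\}}\partial D,
\]
with one summand for each cell of $Y$. Every piece of a summand either lies in $\gamma$ or cancels against another summand. So, with respect to $Y$ and $A$, all edges of each $D$ are covered, as are all edges of $C_j$ under the polygonal nodes of the chosen side. Lemma \ref{lem:sides} shows that Lemma \ref{lem:order}(2) applies. Thus $Y\subseteq H(A)$, and the assertions follow.

Now suppose that $C_i=C_j=C$ with $i<j$ and $j-i$ minimal. A node lies on at most one chord of $C$, so $j\ge i+2$. The segment $x_i,\dots,x_{j-1}$ has distinct cells, all different from $C$. By the first part with $A=\partial C$, they are all $\prec C$. So $x_i$ and $x_{j-1}$ are linked in $C$. Both are active in $C$, so they are equal. Apply the first part again, with $A$ a single edge containing $p(x_i)$. It gives $C_{i+1}\in H(A)$, whereas $H(A)$ is empty by \eqref{eq:hull}.
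\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:qi}]
Put $y_j=p(x_j)$, so that $d_X(y_{j-1},y_j)\le\ell$. For $1\le j-i\le L^{13}$, let $A$ be the smallest subgraph containing a given geodesic from $y_i$ to $y_j$. Lemma \ref{lem:convex} and \eqref{eq:hull} give $3(j-i)\le|A|\le d_X(y_i,y_j)+2$. Hence
\begin{equation}\label{eq:local}
d_X(y_i,y_j)\ge j-i\qquad(0\le j-i\le L^{13}).
\end{equation}
This proves the proposition for $k<L^4$. For larger $k$ we use the usual local-to-global argument, keeping track of the constants.

Consider a subsegment of length at most $4L^4$, and a geodesic between the images of its ends. A geodesic lies within $\delta\log_2 t+1$ of any path of length $t\ge1$ with the same endpoints \cite[III.H.1.6]{BH}. So each point of our geodesic is within $R=O(L\log L)$ of some $y_a$ of the subsegment. Given an index $i$ of the subsegment, connectedness yields a point of the geodesic within $R$ of both $y_a$ and $y_b$, for some $a\le i\le b$. By \eqref{eq:local}, $b-a\le2R$. Thus $y_i$ is within $2R\ell+R\le L^3$ of the geodesic.

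Cut the whole segment into pieces with lengths between $L^4$ and $2L^4$. Let $z_0,\dots,z_h$ be the images of the cut points. Then $L^4\le d_X(z_a,z_{a+1})\le L^5$, and the Gromov products satisfy $(z_{a-1}|z_{a+1})_{z_a}\le L^3$. The four-point condition gives, by induction from each end,
\[
(z_0|z_{a+1})_{z_a}\le L^3+O(\delta),\qquad (z_0|z_h)_{z_a}\le L^3+O(\delta).
\]
By the first inequality and \eqref{eq:local}, $d_X(z_0,z_h)\ge k-3L^3h\ge k/2$. By the second, each $z_a$ is within $2L^3$ of any geodesic from $z_0$ to $z_h$. So each point of that geodesic is within $L^6$ of some $z_a$.
\end{proof}

\subsection{Hypergraphs that cross a geodesic once}
Let $\gamma$ be a finite geodesic edge path in $X$. A polygonal node over $\gamma$ is \emph{isolated for $\gamma$} if no other node of its hypergraph lies over $\gamma$.

\begin{proposition}\label{prop:cut}
Every subpath of $\gamma$ of length $L^{12}$ lies under a node that is isolated for $\gamma$. Consequently, vertices of $\hX$ lying over vertices $a,b$ of $X$ are separated by at least $\lfloor d_X(a,b)/L^{12}\rfloor$ walls.
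\end{proposition}

We first treat short geodesics.

\begin{lemma}\label{lem:isolated}
If $|\gamma|\le L^{12}$, then at least $M|\gamma|/L$ nodes are isolated for $\gamma$.
\end{lemma}

\begin{proof}
Let $Y=H(\gamma)$. In each hypergraph having at least two nodes over $\gamma$, take the subtree spanned by those nodes. Let $t_C$ be the number of chords of $C$ in these subtrees, and let $t_C'$ be the number of these with both ends over $\gamma$. By Proposition \ref{prop:qi}, a segment with both ends over $\gamma$ has length at most $2L^{12}$. So Lemma \ref{lem:convex} applies, and $t_C=0$ unless $C\in Y$.

A subtree has one more node than it has chords. Either one of its nodes does not lie over $\gamma$, or one of its chords has both ends over $\gamma$. Hence at most $\sum_{C\in Y}(t_C+t_C')$ of the $M|\gamma|$ polygonal nodes over $\gamma$ fail to be isolated.

By Lemma \ref{lem:order}(3), the nodes of $C$ over $\gamma$ form an interval of size at most $M\ell+\varphi_C$. An interval of $j$ active nodes contains $\max(0,j-a_C)$ opposite pairs. So \eqref{eq:active} gives $t'_C\le\frac12(b_C+M)$. Let $s(C)$ count covered edges with respect to $Y$ and $\gamma$. If $t_C\ge1$, apply Lemma \ref{lem:sides} to the sides supplied by Lemma \ref{lem:convex}. The cells $C'\prec C$ lie in $Y$, because $Y\cup H(C)$ is supported by $\gamma$. So all edges in $E$ are covered, and
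\[
Ms(C)\ge M(\ell-1)+t_C+t_C'.
\]
This also holds if $t_C=0$, since $s(C)\ge\ell$. Summing and using \eqref{eq:covered}, we get $\sum_C(t_C+t_C')\le M(|\gamma|-2|Y|)$. Thus at least $2M|Y|$ nodes are isolated.

This suffices if $|Y|\ge|\gamma|/L$. Otherwise the cells of $Y$ contain at most $\ell|Y|\le|\gamma|/2$ edges of $\gamma$, and all polygonal nodes over the other edges are isolated.
\end{proof}

Let $J$ be a geodesic edge path of length $L^8$. A hypergraph \emph{follows} $J$ if each endpoint of $J$ is within $L^6$ of the image of one of its nodes.

\begin{lemma}\label{lem:follow}
At most $3ML^{10}$ hypergraphs follow $J$.
\end{lemma}

\begin{proof}
In each such hypergraph choose a segment between two nodes as in the definition. Its length is at least $(L^8-2L^6)/\ell\ge L^7$, and at most $3L^8$ by Proposition \ref{prop:qi}. Suppose that $L$ of these segments have pairwise disjoint sets of cells. Joining the images of their ends to $J$ gives a connected subgraph $A$ with $|A|\le2L^8$. Lemma \ref{lem:convex} gives $|H(A)|\ge L^8$, contrary to \eqref{eq:hull}.

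So a maximal family of the chosen segments with disjoint sets of cells involves at most $3L^9$ cells. Every hypergraph following $J$ has a chord in one of these cells, and a cell has at most $ML$ chords.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cut}]
Let $\gamma_0$ be a subpath of length $L^{12}$, and let $J_1,J_2$ be its initial and terminal subpaths of length $L^8$. At least $ML^{11}$ nodes are isolated for $\gamma_0$, and they belong to distinct hypergraphs. Since $ML^{11}>2ML^8+6ML^{10}$, one of them, say $x$, lies over neither $J_i$ and has a hypergraph that follows neither $J_i$.

If this hypergraph had another node $x'$ over $\gamma$, then the part of $\gamma$ between $p(x)$ and $p(x')$ would contain some $J_i$. By Proposition \ref{prop:qi} the hypergraph would follow $J_i$. So $x$ is isolated for $\gamma$.

For the last assertion, lift a geodesic from $a$ to $b$ to an edge path between the given vertices of $\hX$, inserting paths in the $Q_v$. The lift crosses the wall of each isolated node exactly once.
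\end{proof}

\section{Cubulating, relatively and geometrically}\label{sec:cubulate}

Let $\mc C$ be the CAT(0) cube complex dual to our walls \cite{Sag,HW14}. The group $G$ acts on $\mc C$. There is an equivariant map $x\mapsto\omega_x$ from the vertices of $\hX$ to those of $\mc C$, and the combinatorial distance from $\omega_x$ to $\omega_y$ is the number of walls separating $x$ from $y$. Hyperplanes of $\mc C$ correspond to walls. Two hyperplanes cross exactly when the walls \emph{cross}, that is, when all four intersections of halfspaces are nonempty.

The group and the complexes $Q_i$ are now fixed, and bounds in this section may depend on them. Let $d_G$ be the word metric on $G$ with respect to $B$. We use it to measure distances between central vertices.

\subsection{Projections to factor vertices}
The \emph{carrier} $\Car(W)\subseteq X\oskel$ of a hypergraph $W$ is the union of the boundaries of the cells having a node in $W$. Carriers are uniformly quasiconvex by Proposition \ref{prop:qi}. A central vertex lies on finitely many cells, hence in finitely many carriers.

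For a factor vertex $v$ and a vertex $a\ne v$, let $\pi_v(a)\subseteq G$ be the set of neighbors of $v$ on geodesics from $v$ to $a$. Let $\pi_v(W)$ be the union of the $\pi_v(a)$ over the vertices $a\ne v$ of $\Car(W)$.

\begin{lemma}\label{lem:proj}
There is $\theta$ such that the following hold, in the metric $d_G$, for every factor vertex $v$.
\begin{enumerate}
\item If some geodesic from $a$ to $b$ avoids $v$, then $\pi_v(a)\cup\pi_v(b)$ has diameter at most $\theta$.
\item If $W$ has no node over $v$, then $\pi_v(W)$ has diameter at most $\theta$.
\item If $W$ has a node $h$ over $v$, then each point of $\pi_v(W)$ is within $\theta$ of a vertex adjacent to $v$ in the boundary of a cell having $h$ as a node.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta$ be a quasigeodesic path from $a$ to $b$ that avoids $v$, and let $a'\in\pi_v(a)$ and $b'\in\pi_v(b)$. We recall the standard reason why $d_G(a',b')$ is bounded in terms of the quasigeodesic constants. The path $\beta$ and geodesics $[v,a]\ni a'$ and $[v,b]\ni b'$ form an $R$-slim triangle, with $R$ bounded. From $a'$, follow $[v,a]$ until reaching $a$ or distance $R+1$ from $v$. Then move at most $R$ to reach $\beta$ or $[v,b]$, without meeting $v$. Do the same from $b'$. If either path lands on the other geodesic, return along that geodesic. Otherwise join the two landing points along $\beta$. In both cases $a'$ and $b'$ are joined by a path of bounded length avoiding $v$. Since $X\oskel$ is fine and has finitely many orbits of edges, $d_G(a',b')$ is bounded.

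This proves (1). For (2), join two vertices of $\Car(W)\setminus\{v\}$ by following a segment of $W$, using in each cell a boundary arc that avoids $v$. These paths are uniform quasigeodesics by Proposition \ref{prop:qi}. For (3), recall that $h$ is the only node of $W$ over $v$. Follow a segment towards $h$ in the same way until reaching a cell having $h$ as a node. Then travel along the boundary of that cell to a neighbor of $v$.
\end{proof}

\subsection{Cocompactness}

\begin{proposition}\label{prop:cocompact}
If each $Q_i$ is locally finite and $G_i$-cocompact, then $G$ acts cocompactly on $\mc C$.
\end{proposition}

\begin{lemma}\label{lem:cross}
If $W$ and $W'$ cross, then they have nodes on a common cell, or they contain crossing hyperplanes of some $Q_v$.
\end{lemma}

\begin{proof}
Suppose not. Take the union of the $\partial\widehat C$, for cells $C$ with a node in $W$, and the $1$-skeleta of the cubes met by hyperplanes in $W$. This is a connected graph containing all edges of $W$ and none of $W'$. So all edges of $W$ lie in one halfspace of $W'$, and likewise all edges of $W'$ lie in one halfspace of $W$. No edge leaves the intersection of the other two halfspaces, which must therefore be empty.
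\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cocompact}]
It suffices to show that there are finitely many orbits of finite families $W_1,\dots,W_k$ of pairwise crossing walls. Indeed, $\mc C$ is then finite dimensional, and a maximal cube is determined by its hyperplanes. By Lemma \ref{lem:cross} the carriers of such a family pairwise intersect. Moreover, for each factor vertex $v$,
\begin{equation}\label{eq:meet}
\pi_v(W_i)\cap\pi_v(W_j)\ne\varnothing
\end{equation}
unless $W_i$ and $W_j$ contain crossing hyperplanes of $Q_v$.

\emph{Case 1: for some factor vertex $v$, every $W_j$ has a node $h_j$ over $v$.} By \eqref{eq:meet} and Lemma \ref{lem:proj}(3), the hyperplanes $h_j$ are pairwise at bounded distance in $Q_v$. Cubical neighborhoods of hyperplanes are convex, and finitely many pairwise intersecting convex subcomplexes have a common vertex \cite[Section 3]{HW09}. So some vertex of $Q_v$ is at bounded distance from all the $h_j$. Local finiteness and cocompactness leave finitely many orbits of such families.

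\emph{Case 2: for each factor vertex $v$, some wall of the family has no node over $v$.} Choose a point $g_v$ in the $\pi_v$-projection of that wall. By \eqref{eq:meet} and Lemma \ref{lem:proj}(2), every $\pi_v(W_j)$ contains a point within $\theta$ of $g_v$. Lemma \ref{lem:proj} now gives:
\begin{itemize}
\item[(a)] if $v\notin\Car(W_j)$, then all of $\pi_v(W_j)$ is within $2\theta$ of $g_v$;
\item[(b)] if $v\in\Car(W_j)$, then some central vertex of $\Car(W_j)$ is within $2\theta$ of $g_v$.
\end{itemize}
For (b), note that a neighbor of $v$ in $\Car(W_j)$ belongs to $\pi_v(W_j)$.

Choose a vertex $x$ minimizing $r(x)=\max_jd_X(x,\Car(W_j))$. In a hyperbolic graph, finitely many pairwise intersecting, uniformly quasiconvex sets all meet one ball, of radius independent of their number \cite{CDV}. So $r(x)$ is bounded. Put $g=x$ if $x$ is central, and $g=g_x$ otherwise. We claim that every $\Car(W_j)$ has a central vertex at bounded $d_G$-distance from $g$. This leaves finitely many orbits of families.

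If $r(x)=0$, the claim is trivial or follows from (b). Suppose that $r(x)>0$. Then $\pi_v(x)$ is within $3\theta$ of $g_v$ for every factor vertex $v\ne x$. Otherwise, by (a) and Lemma \ref{lem:proj}(1), every geodesic from $x$ to a carrier $\Car(W_j)$ not containing $v$ would pass through $v$, and we would have $r(v)<r(x)$.

Follow a shortest path from $x$ to $\Car(W_j)$; by (b) we may assume that it is nontrivial. By (a), its first central vertex is within $2\theta$ of $g$, and successive central vertices are within $5\theta$ of each other. By (b), its last central vertex is within $5\theta$ of a central vertex of $\Car(W_j)$. The path has bounded length, so the claim follows.
\end{proof}

\subsection{Stabilizers}

\begin{proposition}\label{prop:stab}
If every $Q_i$ is a point, then every infinite stabilizer of a cube of $\mc C$ is conjugate to a factor.
\end{proposition}

We need a standard fact, whose proof we include.

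\begin{lemma}\label{lem:bounded}
An infinite subgroup $P\le G$ with bounded orbits in $X$ fixes exactly one vertex, which is a factor vertex.
\end{lemma}

\begin{proof}
A subgroup fixing a central vertex is trivial. A subgroup fixing distinct factor vertices $v,v'$ acts freely on the finite set $\pi_v(v')$, and so is finite. It remains to find a fixed vertex.

Let $Z$ be the $P$-invariant set of vertices minimizing $r(x)=\max_{g\in P}d_X(x,g)$. If $x,x'\in Z$ and $v\notin\{x,x'\}$ is a factor vertex, then $\pi_v(x)\cup\pi_v(x')$ has diameter at most $2\theta$. Otherwise, for each $g\in P$, the geodesics to $g$ from one of $x,x'$ would pass through $v$, giving $r(v)<r(x)$.

Suppose that $Z$ contains distinct vertices $x,x'$. A geodesic from $x$ to another point of $Z$ has bounded length. Its first central vertex is $x$ or lies within $2\theta$ of $\pi_x(x')$, and its successive central vertices are within $2\theta$ of each other. So $Z$ is finite, and a finite index subgroup of $P$ fixes $x$ and $x'$. This is impossible, so $Z$ is a single vertex.
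\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
Let $P$ be the pointwise stabilizer of a cube with infinite stabilizer, and let $\omega$ be a vertex of that cube. By Proposition \ref{prop:cut}, $P$ has bounded orbits in $X$. Let $v$ be its unique fixed vertex. The finitely many walls separating $\omega$ from $\omega_v$ are permuted by $P$. If $W$ were one of them, a finite index subgroup of $P$ would act freely on $\pi_v(W)$, which is finite and nonempty by Lemma \ref{lem:proj}(2). Hence $\omega=\omega_v$. So the cube is the single vertex $\omega_v$, and its stabilizer $P$ equals the stabilizer of $v$.
\end{proof}

\subsection{Properness}

\begin{proposition}\label{prop:proper}
If each $G_i$ acts metrically properly on $Q_i$, then $G$ acts metrically properly on $\mc C$.
\end{proposition}

\begin{proof}
Suppose that at most $t$ walls separate the central vertices $1$ and $g$. Let $\gamma$ be a geodesic in $X$ with vertices $1=g_0,v_1,g_1,\dots,v_k,g_k=g$. Proposition \ref{prop:cut} bounds $k$ in terms of $t$. Lift $\gamma$ to $\hX$ by inserting a combinatorial geodesic $\gamma_j$ in each $Q_{v_j}$.

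Let $h$ be a hyperplane crossed by $\gamma_j$ whose wall $W$ does not separate $1$ from $g$. Then the lift crosses another node of $W$, which does not lie over $v_j$. So $\Car(W)$ contains a vertex of $\gamma$ other than $v_j$, and $\pi_{v_j}(W)$ contains $g_{j-1}$ or $g_j$. By Lemma \ref{lem:proj}(3), $h$ is a node of a cell with a central vertex within $\theta$ of $g_{j-1}$ or $g_j$. The number of such nodes is at most a constant $t_0$.

Thus $|\gamma_j|\le t+t_0$. Properness of the actions of the factors leaves finitely many possibilities for each $g_{j-1}^{-1}g_j$, and so for $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:window}(1)]
For (a), take every $Q_i$ to be a point. Each factor fixes a vertex $\omega_v$, so the action on $\mc C$ is relatively geometric by Propositions \ref{prop:cocompact} and \ref{prop:stab}. Its orbits are unbounded by Lemmas \ref{lem:infinite} and \ref{lem:bounded} and Proposition \ref{prop:cut}.

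The ``if'' parts of (b) and (c) follow from Propositions \ref{prop:cocompact} and \ref{prop:proper}. The converse in (c) holds because the factors embed. For the converse in (b) we use a theorem of Sageev and Wise \cite[Theorem 1.1]{SW}: if a relatively hyperbolic group acts properly and cocompactly on a CAT(0) cube complex, then every full relatively quasiconvex subgroup acts cocompactly on a convex subcomplex. This applies to the peripheral subgroups $G_i$.
\end{proof}

\section{Property (T) at density \texorpdfstring{$\frac14$}{1/4} and above}\label{sec:T}

In this section we prove Theorem \ref{thm:window}(2). Write a relator as $s_1\cdots s_\ell$, with indices modulo $\ell$. The symbol $\avg$ denotes the average over the $N$ relators and over $j\in\mathbb Z/\ell$. Let $\nu>0$ be the least value of $\mu$ on reduced words of length two.

\subsection{Correlations along the relators}
For a function $f$ on reduced words of a fixed length at least two, put
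\[
f^\circ(wss')=f(wss')-\sum_{s''}\mathsf P(s,s'')f(wss'').
\]
For $1\le t\le\ell/2$ and $a=\lceil t/2\rceil$, define the bilinear form
\[
\beta_t(e,f)=\avg\ e(s_j\cdots s_{j+a})\,f^\circ(s_{j+a}\cdots s_{j+t+1}).
\]
Let $\|\beta_t\|$ be the maximum of $|\beta_t(e,f)|$ over functions $e,f$ with values $\pm1$.

\begin{lemma}\label{lem:corr}
If $c'$ is large enough and $N\ge c'\ell^{-1}|\Sl|^{1/4}$, the following hold with overwhelming probability.
\begin{enumerate}
\item $\sum_{1\le t\le\ell/2}\|\beta_t\|\le\nu/16$.
\item The frequency of each reduced word $ss'$ among the words $s_js_{j+1}$ is within $\ell^{-2}$ of $\mu(ss')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $N$ is exponentially large in $\ell$, (2) follows from \eqref{eq:markov} and Hoeffding's inequality.

For (1), fix $t,e,f$, and let $Z$ be the sum of the $\ell$ terms contributed by one relator. Split the indices $j$ into four intervals of nearly equal size. Each interval involves fewer than $\ell$ consecutive letters. By \eqref{eq:markov}, their law is bounded by a constant multiple of $\mu$. Under $\mu$ the successive terms are martingale differences bounded by $2$. So Azuma's inequality gives
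\[
\mathbb P(|Z|>y)\le c_2\exp\bigl(-y^2/(c_2\ell)\bigr).
\]
Thus $Z$, and hence $Z-\mathbb EZ$, has sub-Gaussian norm $O(\sqrt\ell)$. Hoeffding's inequality for independent sub-Gaussian variables \cite[Section 2.6]{Ver} yields
\[
\mathbb P\bigl(|\beta_t(e,f)-\mathbb E\beta_t(e,f)|>y\bigr)\le2\exp(-y^2\ell N/c_3).
\]
Also $\mathbb E\beta_t(e,f)=O(\rho^{\ell/2})$ by \eqref{eq:markov}. There are $\exp(O(\lambda^{t/2}))$ pairs $(e,f)$. So, outside an event of probability at most $\ell\exp(-\ell)$, we have for all $t$
\[
\|\beta_t\|=O\Bigl(\sqrt{(\lambda^{t/2}+\ell)/(\ell N)}+\rho^{\ell/2}\Bigr).
\]
The sum over $t\le\ell/2$ is $O\bigl(\sqrt{\lambda^{\ell/4}/(\ell N)}\bigr)+o(1)$, which is at most $\nu/16$ when $c'$ is large.
\end{proof}

Now let $e$ and $f$ take values in the unit ball of a real Hilbert space, and replace the product in $\beta_t$ by the inner product. Grothendieck's inequality \cite[Theorem 3.5.1]{Ver} then says that
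\begin{equation}\label{eq:groth}
|\beta_t(e,f)|\le2\|\beta_t\|.
\end{equation}
It was used in \cite{GV} as a substitute for spectral bounds on sparse random graphs, and it plays the same role here.

\subsection{Almost invariant vectors}

\begin{proof}[Proof of Theorem \ref{thm:window}(2)]
Assume the conclusions of Lemma \ref{lem:corr}, and suppose that $G$ does not have Property (T). Then $G$ acts orthogonally on a real Hilbert space $\mc H$ without nonzero invariant vectors, and some unit vector $\xi$ satisfies $\|s\xi-\xi\|\le\ell^{-3}$ for all $s\in B$.

\emph{Step 1: an almost harmonic function.} Give $\mc H^B$ the norm $\|x\|^2=\sum_su(s)^2\|x(s)\|^2$, and define
\[
(\Phi x)(s)=\sum_{s'}\mathsf P(s,s')\,s'x(s').
\]
By convexity and stationarity, $\|\Phi\|\le1$. If $\Phi x=x$, strict convexity gives $x(s)=s'x(s')$ whenever $ss'$ is reduced. Then $x$ takes a single value $x_i$ on each $B_i$. If $n\ge3$, the $x_i$ are equal and invariant. If $n=2$, every letter exchanges $x_1$ and $x_2$, since the $B_i$ are symmetric, and each $B_i$ has stationary mass $\frac12$. In both cases $\sum_su(s)^2x(s)$ is invariant, hence zero. So the constant function $\xi$ is orthogonal to all fixed vectors of $\Phi$.

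By the mean ergodic theorem, $x=\eta(1+\eta-\Phi)^{-1}\xi$ tends to $0$ as $\eta\downarrow0$. Fix $\eta>0$ such that $\|x(s)\|\le\frac12$ for all $s$. The function $D=\Phi x-x=\eta(x-\xi)$ satisfies
\begin{equation}\label{eq:drift}
\|D(s)\|\le2\eta,\qquad\langle D(s),\xi\rangle\le-\eta/2.
\end{equation}
For reduced $ss'$ put $\psi(ss')=s'x(s')-x(s)-D(s)$, and let $\Psi=\max\|\psi(ss')\|$. By construction $\sum_{s'}\mathsf P(s,s')\psi(ss')=0$.

Along a relator put $g_j=s_1\cdots s_j\in G$, which is $\ell$-periodic in $j$, and put $v_j=g_j\psi(s_js_{j+1})$. The differences $g_{j+1}x(s_{j+1})-g_jx(s_j)$ sum to zero, so
\begin{equation}\label{eq:closed}
\sum_{j=1}^{\ell}g_j\bigl(\psi(s_js_{j+1})+D(s_j)\bigr)=0.
\end{equation}
Pair this with $\xi$ and use $\|g_j^{-1}\xi-\xi\|\le\ell^{-2}$. We get
\[
\bigl|\avg\langle\psi(s_js_{j+1})+D(s_j),\xi\rangle\bigr|\le\ell^{-2}(\Psi+2\eta).
\]
The $\mu$-mean of $\psi$ is zero, so $\avg\langle\psi(s_js_{j+1}),\xi\rangle=O(\ell^{-2}\Psi)$ by Lemma \ref{lem:corr}(2). Together with \eqref{eq:drift} this gives $\eta=O(\ell^{-2}\Psi)$. In particular $\Psi>0$. By \eqref{eq:closed}, every relator satisfies
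\begin{equation}\label{eq:small}
\Bigl\|\sum_{j=1}^{\ell}v_j\Bigr\|\le2\ell\eta=O(\Psi/\ell).
\end{equation}

\emph{Step 2: the increments are almost orthogonal.} Let $1\le t\le\ell/2$ and $a=\lceil t/2\rceil$. The vector $g_{j+a}^{-1}v_j$ is a function $e$ of the word $s_j\cdots s_{j+a}$. The vector
\[
g_{j+a}^{-1}v_{j+t}=s_{j+a+1}\cdots s_{j+t}\,\psi(s_{j+t}s_{j+t+1})
\]
is a function $f$ of the word $s_{j+a}\cdots s_{j+t+1}$, and $f^\circ=f$. Both functions are bounded by $\Psi$. So \eqref{eq:groth} gives $|\avg\langle v_j,v_{j+t}\rangle|\le2\|\beta_t\|\Psi^2$.

This average is unchanged when $t$ is replaced by $\ell-t$. Also $\avg\|v_j\|^2\ge\nu\Psi^2/2$ by Lemma \ref{lem:corr}(2). Therefore
\[
\avg\Bigl\langle v_j,\sum_{t=0}^{\ell-1}v_{j+t}\Bigr\rangle\ge\Bigl(\frac\nu2-4\sum_{1\le t\le\ell/2}\|\beta_t\|\Bigr)\Psi^2\ge\frac\nu4\Psi^2.
\]
By \eqref{eq:small} the left side is $O(\Psi^2/\ell)$. For large $\ell$ this is a contradiction.
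\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
Since $|\Sl|$ grows exponentially, Theorem \ref{thm:window}(1) applies when $d<1/4$, and Theorem \ref{thm:window}(2) applies when $d\ge1/4$. A group with Property (T) fixes a point in every action on a finite dimensional CAT(0) cube complex \cite{NR}. If such an action of $G$ were proper or relatively geometric, then $G$ would be finite or conjugate into a factor. For $d<1/2$ both are excluded by Lemma \ref{lem:infinite}.
\end{proof}

\end{document}
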